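# Coloring even-hole-free graphs is NP-complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that deciding whether an even-hole-free graph is $k$-colorable, with $k$ part of the input, is NP-complete. This answers a long-standing open question. The problem remains hard when all holes are longer than any prescribed constant, the chromatic number is $\omega$ or $\omega+1$, and deleting two cliques leaves an interval graph. We also prove that Clique Cover is NP-complete on even-hole-free graphs.

## 1. Introduction

A *hole* is an induced cycle of length at least four. A graph is *even-hole-free* if all its holes have odd length. The length of a path or cycle is its number of edges. We write $\chi$, $\chi_f$ and $\omega$ for the chromatic number, fractional chromatic number and clique number, and $[m]=\{1,\dots,m\}$.

The structure theory of even-hole-free graphs closely parallels that of perfect graphs, and perfect graphs can be colored in polynomial time [10]. Whether even-hole-free graphs can also be colored in polynomial time is one of the main questions about the class. It is stated as open in Vušković's survey [18] and, for example, in [2, 4, 5, 9, 16].

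### Previous results

Even-hole-free graphs can be recognized in polynomial time [8], and a maximum clique can be found in polynomial time (see [18]). Chudnovsky and Seymour [7] proved that they satisfy $\chi\le 2\omega-1$. Polynomial-time coloring algorithms are known for the following even-hole-free graphs:

- diamond-free graphs (Kloks, Müller and Vušković [12]);
- pan-free graphs (Cameron, Chaplick and Hoàng [2]);
- cap-free graphs (Cameron, da Silva, Huang and Vušković [3]);
- graphs with no star cutset (Le [13]);
- odd rings (Maffray, Penev and Vušković [14]);
- $2P_3$-free graphs (Penev [16]).

The strongest general algorithmic results are due to Chudnovsky, Gartland, Hajebi, Lokshtanov and Spirkl. They proved that $k$-colorability of even-hole-free graphs is decidable in polynomial time for each fixed $k$ [4]. They also proved that these graphs have polylogarithmic tree-independence number, so a maximum weight stable set can be found in quasi-polynomial time [5].

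### New results

**Theorem 1.** *It is NP-complete to decide, given an even-hole-free graph $G$ and an integer $k$, whether $\chi(G)\le k$.*

Membership in NP is clear. We prove hardness in the following stronger form.

**Theorem 2.** *Fix an odd integer $t\ge1$. From a 3-CNF formula one can construct in polynomial time a graph $G$ and an integer $k$ such that:*

- **(a)** *$\chi(G)=k$ if the formula is satisfiable, and $\chi(G)=k+1$ otherwise;*
- **(b)** *every hole of $G$ has odd length, at least $t+4$ and at most $9t+6$;*
- **(c)** *$\omega(G)=\chi_f(G)=k$;*
- **(d)** *$G$ has two cliques whose deletion leaves an interval graph;*
- **(e)** *every induced path of $G$ has at most $27t+22$ vertices.*

The additional properties rule out several natural routes to positive results.

*Long holes.* Graphs whose holes are all even and of length at least six are perfect [6], and so can be colored in polynomial time. By (b), coloring is hard when all holes are odd, however long they are required to be.

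*Rounding the fractional bound.* The main theorem of [14] implies that $\chi=\lceil\chi_f\rceil$ for rings. By (a) and (c), this equality fails for even-hole-free graphs, and it is NP-hard to decide whether it holds.

*Width and induced paths.* By (d), our graphs have path decompositions in which each bag is a union of three cliques. Their tree-independence number is therefore at most three. By (e) with $t=1$, coloring is also hard for even-hole-free graphs with no induced path on 50 vertices.

Our second result concerns covering the vertex set by cliques. To our knowledge, the complexity of this problem on even-hole-free graphs was also unknown.

**Theorem 3.** *It is NP-complete to decide, given an even-hole-free graph $G$ and an integer $k$, whether $V(G)$ is a union of at most $k$ cliques. For each fixed odd $t\ge1$, this remains true when all holes have length between $t+4$ and $6t+9$.*

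### Outline

We use the standard encoding of list coloring by a clique with one vertex for each color. The difficulty is to choose lists for which this clique creates no even hole.

If all lists are initial segments of one ordered set, as in the $\mu$-colorings of Bonomo and Cecowski [1], then no hole contains two color vertices. We use three ordered sets of colors, called palettes. A gadget called a *link* passes one bit of information from one palette to another while keeping all holes odd. Three links in series form a *wire*, which leaves a central clique and returns to it along an odd hole. The use of cycles attached to a central clique was suggested by Marx's work on list edge coloring [15].

The case $t=1$ suffices for Theorem 1, and the reader may wish to keep it in mind.

## 2. The construction

Fix an odd integer $t\geq 1$.

### 2.1. The formula

We first transform the input into an equisatisfiable formula $\Phi$ in which every clause has two or three literals, and every variable occurs exactly twice positively and once negatively. This is standard (cf. Tovey [17]).

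Start with three literals per clause, and duplicate every clause so that each variable occurs at least twice. Replace the $r$ occurrences of a variable by new variables $z_1,\dots,z_r$. Add the clauses $\neg z_i\vee z_{i+1}$, with indices modulo $r$; these force the new variables to be equal. Each new variable now occurs three times, with both signs. If it occurs twice negatively, reverse its sign everywhere.

Let $n$ be the number of variables of $\Phi$. There are $3n$ occurrences of literals.

### 2.2. Colors and lists

The three *palettes* are the disjoint ordered sets
$$A=\{1<2<\dots<6n\},\qquad B=\{\beta_1<\beta_2\},\qquad C=\{\gamma_1<\gamma_2\}.$$
Put $K=A\cup B\cup C$ and $k=|K|=6n+4$.

We will define a graph $H$ and a list $L(v)\subseteq K$ for each vertex $v$ of $H$. An *$L$-coloring* is a proper coloring in which every vertex receives a color from its list.

The graph $G$ is obtained from $H$ by adding $K$ as a clique, with
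$$x\in K\text{ adjacent to }v\in V(H)\quad\Longleftrightarrow\quad x\notin L(v).$$
In a $k$-coloring of $G$, we can name each color after the vertex of $K$ that receives it. Thus **$G$ is $k$-colorable if and only if $H$ has an $L$-coloring.**

### 2.3. Terminals and stations

For each occurrence $o$ of a literal, $H$ has six vertices called *terminals*:
$$u_o,\quad b_o,\quad b'_o,\quad c_o,\quad c'_o,\quad v_o.$$
The terminals are partitioned into cliques called *stations*, each with an associated palette:

- the central station $Q$, consisting of all vertices $u_o$ and $v_o$, has palette $A$;
- each station $\{b_o,b'_o\}$ has palette $B$;
- each station $\{c_o,c'_o\}$ has palette $C$.

An edge within a station is a *station edge*.

Each terminal $p$ has a list $L(p)$ and a subset $E(p)\subseteq L(p)$. Both are initial segments of its palette. In an $L$-coloring, we call $p$ *early* if its color is in $E(p)$, and *late* otherwise.

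For $b_o$ and $b'_o$, put $L=B$ and $E=\{\beta_1\}$. For $c_o$ and $c'_o$, put $L=C$ and $E=\{\gamma_1\}$. In each of these stations, one terminal must be early and the other late.

To define the lists in $Q$, partition $A$ into intervals called *blocks*. There is one block of size three for each variable, and one block of size $h$ for each clause with $h$ literals. These sizes sum to $6n$.

Suppose a variable has block $\{s+1,s+2,s+3\}$, positive occurrences $o_1,o_2$ and negative occurrence $o_3$. The terminals belonging to this block are the following.

| Terminal | $L$ | $E$ |
|---|---|---|
| $u_{o_1}$ | $[s+2]$ | $[s+1]$ |
| $u_{o_2}$ | $[s+3]$ | $[s+2]$ |
| $u_{o_3}$ | $[s+3]$ | $[s+1]$ |

Suppose a clause has block $\{s+1,\dots,s+h\}$. The terminals belonging to this block are the $h$ vertices $v_o$ with $o$ in the clause. For each of them put
$$L(v_o)=[s+h],\qquad E(v_o)=[s+h-1].$$

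### 2.4. Links

Let $p,q$ be terminals with different palettes. Put $\Lambda=L(p)\cup L(q)$ and $\lambda=|\Lambda|$. The two lists are disjoint and each has at least two colors, so $\lambda\ge4$.

The *link* between $p$ and $q$ consists of $p$, $q$, new disjoint cliques $W_1,\dots,W_{3t}$, and two new vertices $f,g$. The cliques form three *sections*, with the following sizes.

| Section | Indices | Size of $W_i$, $i$ odd | Size of $W_i$, $i$ even |
|---|---|---|---|
| left | $1\le i\le t$ | $\lambda-2$ | $2$ |
| middle | $t+1\le i\le 2t$ | $\lambda-1$ | $1$ |
| right | $2t+1\le i\le 3t$ | $\lambda-2$ | $2$ |

Put $W_0=\{p\}$ and $W_{3t+1}=\{q\}$. Add all edges between $W_i$ and $W_{i+1}$ for $0\le i\le3t$. Join $f$ to every vertex of $W_t\cup W_{t+1}$, and join $g$ to every vertex of $W_{2t}\cup W_{2t+1}$. The link has no other edges.

Every vertex of $W_1\cup\dots\cup W_{3t}$ has list $\Lambda$, and
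$$L(f)=E(p)\cup L(q),\qquad L(g)=L(p)\cup E(q).$$
The definition is symmetric under the reversal that exchanges $p$ with $q$ and $f$ with $g$.

For $t=1$ the link is shown below. Here $W_2$ is a single vertex, and $W_1,W_3$ have size $\lambda-2$.

```
            f      g
          /   \  /   \
  p --- W1 --- W2 --- W3 --- q
```

### 2.5. Wires

For every occurrence $o$, add links between the three pairs
$$(u_o,b_o),\qquad (b'_o,c_o),\qquad (c'_o,v_o).$$
These links, together with the edges $b_ob'_o$ and $c_oc'_o$, form the *wire* of $o$. This completes the definition of $H$, and hence of $G$.

Every terminal lies in exactly one link. Thus the links partition $V(H)$, and the edges between different links are exactly the station edges. There are $9n$ links, each with $O(tn)$ vertices, so the construction takes polynomial time.

## 3. All holes are odd

The lists have two properties that we will use.

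- **(L1)** Every list meets every palette in an initial segment, possibly empty.
- **(L2)** If two vertices of $H$ are adjacent, then one of their lists contains the other.

Property (L1) is immediate from the definitions. For (L2), the lists at the ends of a station edge are initial segments of the same palette. Every edge of a link has an end with list $\Lambda$, and $\Lambda$ contains all lists in that link.

Call $r_0=p$, $r_1=f$, $r_2=g$ and $r_3=q$ the *ports* of a link.

**Lemma 4.** *A link is an interval graph. For $0\le i<j\le3$, every induced path in the link from $r_i$ to $r_j$ has length $(j-i)t+1$.*

*Proof.* Represent every vertex of $W_m$ by the real interval $[m,m+1]$, represent $f$ by the point $t+1$, and represent $g$ by the point $2t+1$. This is an interval representation of the link.

Each of the cliques $W_{it+1},\dots,W_{jt}$ separates $r_i$ from $r_j$ in the link. A path between these ports therefore contains a vertex of each of these cliques. Choose one such vertex from each. Together with $r_i$ and $r_j$, they already form a path from $r_i$ to $r_j$. An induced path can therefore have no other vertices. ∎

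**Proposition 5.** *Every hole of $G$ has odd length, at least $t+4$ and at most $9t+6$.*

*Proof.* Let $Z$ be a hole. Since $K$ is a clique, $Z$ has at most two vertices in $K$. If it has two, they are consecutive on $Z$.

**Case 0: $Z$ has no vertex in $K$.**

Interval graphs have no holes, so $Z$ is not contained in one link. Hence it contains a terminal.

The neighborhood in $H$ of a terminal is the union of two cliques: the rest of its station, and its neighbors in its link. At each terminal on $Z$, the hole therefore uses one station edge and one link edge. So whenever $Z$ enters a link at one terminal, it leaves at the other.

It follows that $Z$ traverses an entire wire, from some $u_o$ to $v_o$. These two vertices are adjacent. Thus $Z$ consists of three paths through links and three station edges. By Lemma 4 its length is
$$3(3t+1)+3=9t+6,$$
which is odd.

**Case 1: $Z$ has exactly one vertex $x$ in $K$.**

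The path $P=Z-x$ is induced in $H$ and has length at least two. The color $x$ belongs to the list of every interior vertex of $P$, and to the list of neither end.

Suppose first that $P$ has no station edge. Then it lies in one link, and $x\in\Lambda$. By symmetry assume that $x\in L(p)$. The only vertices of this link whose lists can omit $x$ are $f$ and $q$, so these are the ends of $P$. By Lemma 4, $P$ has length $2t+1$. Thus $Z$ has odd length $2t+3$, which is in the required range.

Now suppose that $P$ has a station edge $pp'$. Deleting this edge splits $P$ into two subpaths, starting at $p$ and $p'$. We claim that each has length $0$, $t+1$ or $3t+1$.

Consider the subpath starting at $p$, and suppose it has positive length. Then $p$ is an interior vertex of $P$, so $x\in L(p)$. An induced path has at most two vertices in any station, so the subpath continues into the link containing $p$. Label the ports of this link $p,f,g,q$ as above.

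Since $q$ has a different palette, $x\notin L(q)$, and $q$ is not an interior vertex of $P$. The subpath therefore stays in the link. Its last vertex has a list omitting $x$, and so is $f$ or $q$. By Lemma 4 its length is $t+1$ or $3t+1$. The same argument applies to $p'$, proving the claim.

Both subpaths thus have even length, and at least one has positive length. The hole has three further edges. Its length is odd and lies between $t+4$ and $6t+5$.

**Case 2: $Z$ has exactly two vertices $x,y$ in $K$.**

The path $P=Z-\{x,y\}$ is induced in $H$ and has length at least one. The list of one end contains $x$ but not $y$. The list of the other end contains $y$ but not $x$. The list of every interior vertex contains both.

By (L1), $x$ and $y$ belong to different palettes. By (L2), $P$ has length at least two, so every edge of $P$ is incident with an interior vertex. No terminal is an interior vertex, because the list of a terminal lies in one palette. Hence $P$ has no station edge, and it lies in one link.

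Both $x$ and $y$ belong to the set $\Lambda$ of this link. We may assume that $x\in L(p)$ and $y\in L(q)$. The end whose list omits $y$ is then $r_0$ or $r_2$. The end whose list omits $x$ is $r_1$ or $r_3$.

The indices of the ends differ by one or three. By Lemma 4, $P$ has length $t+1$ or $3t+1$. Thus $Z$ has length $t+4$ or $3t+4$, and both are odd. ∎

## 4. The chromatic number

**Lemma 6.** *Let the terminals $p,q$ of a link be colored from their lists. This coloring extends to an $L$-coloring of the link if and only if at least one of $p,q$ is early. It always extends to an $L$-coloring of the link with $f$ deleted.*

*Proof.* Let $\varphi$ be an $L$-coloring of the link. Two consecutive cliques in the same section form a clique of size $\lambda$, so they use complementary subsets of $\Lambda$. Since $t$ is odd, the first and last cliques of each section use the same colors. Thus, for some color $\mu$,
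$$\varphi(W_1)=\varphi(W_t),\qquad \varphi(W_{t+1})=\varphi(W_{2t})=\{\mu\},\qquad \varphi(W_{2t+1})=\varphi(W_{3t}).$$

The clique $W_t\cup W_{t+1}\cup\{f\}$ has size $\lambda$, so it uses every color of $\Lambda$. The color $\varphi(p)$ does not appear on $W_1$, and hence does not appear on $W_t$. Therefore $\varphi(p)\in\{\mu,\varphi(f)\}$.

If $p$ is late, then $\varphi(p)\notin L(f)$, so $\varphi(p)=\mu$. Symmetrically, if $q$ is late, then $\varphi(q)=\mu$. The lists of $p$ and $q$ are disjoint, so they cannot both be late.

Conversely, let $p,q$ have colors $x\in L(p)$ and $y\in L(q)$. Extend the coloring as follows.

- In the left and right sections, use $\Lambda\setminus\{x,y\}$ on $W_i$ for odd $i$, and $\{x,y\}$ for even $i$.
- In the middle section, use $\Lambda\setminus\{y\}$ on $W_i$ for odd $i$, and $y$ for even $i$.
- Give $g$ the color $x$.

This is an $L$-coloring of the link with $f$ deleted, and no neighbor of $f$ has color $x$. If $p$ is early, then $x\in L(f)$, and we can give $f$ the color $x$. The case in which $q$ is early follows by symmetry. ∎

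**Lemma 7.** *An $L$-coloring of $Q$ extends to an $L$-coloring of $H$ if and only if, for every occurrence $o$, at least one of $u_o,v_o$ is early.*

*Proof.* In an $L$-coloring of $H$, Lemma 6 and the station edges give
$$u_o\text{ late}\Rightarrow b_o\text{ early}\Rightarrow b'_o\text{ late}\Rightarrow c_o\text{ early}\Rightarrow c'_o\text{ late}\Rightarrow v_o\text{ early}.$$

For the converse, we can treat the wires separately. If $u_o$ is early, make $b'_o,c'_o$ early and $b_o,c_o$ late. Otherwise $v_o$ is early, and we make $b_o,c_o$ early and $b'_o,c'_o$ late. In both cases every link of the wire has an early terminal, so Lemma 6 applies. ∎

We next define the *standard colorings* of $Q$. Choose any truth assignment, and select one occurrence in each clause.

- For a variable with block $\{s+1,s+2,s+3\}$, color $(u_{o_1},u_{o_2},u_{o_3})$ with $(s+1,s+2,s+3)$ if the variable is true, and with $(s+2,s+3,s+1)$ if it is false.
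- For a clause with block $\{s+1,\dots,s+h\}$ and selected occurrence $o$, give $v_o$ the color $s+h$. Use $s+1,\dots,s+h-1$ on the other terminals of the block.

This is always an $L$-coloring of $Q$. In it, $u_o$ is early exactly when the literal at $o$ is true, and $v_o$ is late exactly when $o$ is selected.

**Proposition 8.** *$H$ has an $L$-coloring if and only if $\Phi$ is satisfiable.*

*Proof.* Given a satisfying assignment, select a true literal in each clause. The resulting standard coloring extends to $H$ by Lemma 7.

Conversely, consider an $L$-coloring of $H$. The terminals belonging to each block use exactly the colors of that block. To see this, proceed through the blocks in increasing order. If the current block is $\{s+1,\dots,s+h\}$, the terminals of the earlier blocks use all of $[s]$. The $h$ terminals of the current block have lists contained in $[s+h]$. Since $Q$ is a clique, they use the remaining $h$ colors.

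For each variable, use the notation of Section 2.3. Declare the variable false if $u_{o_3}$ is early, and true otherwise. If $u_{o_3}$ is early, it has color $s+1$. This forces $u_{o_1}$ to have color $s+2$ and $u_{o_2}$ to have color $s+3$, so both are late. Consequently, whenever a terminal $u_o$ is early, the literal at $o$ is true.

Every clause has an occurrence $o$ for which $v_o$ receives the last color of the clause's block. This terminal is late. By Lemma 7, $u_o$ is early, so the clause is satisfied. ∎

Propositions 5 and 8 prove Theorem 1. For Theorem 2 we need one more fact.

**Proposition 9.** *Whether or not $\Phi$ is satisfiable, $\chi(G)\le k+1$ and $\omega(G)=\chi_f(G)=k$.*

*Proof.* Color each $x\in K$ with $x$. Give $Q$ a standard coloring, and properly color the other stations from their lists. By Lemma 6, this extends to all of $G$ except the vertex $f$ of each link. The omitted vertices form a stable set, so $\chi(G)\le k+1$.

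We have $k\le\omega(G)\le\chi_f(G)$, since $K$ is a clique. To prove $\chi_f(G)\le k$, it suffices to assign two elements of $K\times\{1,2\}$ to each vertex so that adjacent vertices receive disjoint sets.

Choose two $L$-colorings $\varphi_1,\varphi_2$ of the stations such that every terminal is early in at least one of them. On $Q$, take standard colorings with opposite truth assignments and with different selected occurrences in each clause. On every other station, take its two possible colorings.

Assign $\{(x,1),(x,2)\}$ to each $x\in K$, and assign
$$\{(\varphi_1(p),1),(\varphi_2(p),2)\}$$
to each terminal $p$. We extend this assignment over each link, giving every vertex $w$ two elements of $L(w)\times\{1,2\}$. Such an extension causes no conflict with $K$. Let $p,q$ be the terminals of the link.

If each of $\varphi_1,\varphi_2$ makes at least one of $p,q$ early, extend both colorings by Lemma 6. Then use the displayed formula for all vertices of the link.

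Otherwise, $p,q$ are both late in one coloring and both early in the other. By Lemma 6, the pairs of terminal colors
$$(\varphi_1(p),\varphi_2(q))\quad\text{and}\quad(\varphi_2(p),\varphi_1(q))$$
extend to $L$-colorings $\psi_1$ and $\psi_2$ of the link. Let $\sigma$ be the permutation of $K\times\{1,2\}$ that exchanges $(y,1)$ and $(y,2)$ for every $y\in L(q)$ and fixes all other elements. Assign
$$\{\sigma(\psi_1(w),1),\ \sigma(\psi_2(w),2)\}$$
to each vertex $w$ of the link. This is a two-element subset of $L(w)\times\{1,2\}$, and adjacent vertices receive disjoint sets. At $p$ and $q$ it agrees with the sets already assigned. ∎

**Proof of Theorem 2.** Parts (a), (b) and (c) follow from Propositions 5, 8 and 9.

Placing the interval representations from Lemma 4 end to end shows that a wire with $u_o,v_o$ deleted is an interval graph. These graphs are the components of $G-(K\cup Q)$, which proves (d).

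Each such component contains $3(3t+2)-2=9t+4$ of the cliques $W_i$, counting the remaining terminals. An induced path with at least three vertices uses at most one vertex from each of these cliques, since vertices in the same clique have the same closed neighborhood. Within the component, the vertices $f$ and $g$ have cliques as neighborhoods, so they can occur only as ends of the path. An induced path in the component therefore has at most $9t+6$ vertices.

An induced path of $G$ meets each of $K$ and $Q$ in at most two vertices, and two vertices in the same clique are consecutive. Deleting them leaves at most three subpaths. The path thus has at most $4+3(9t+6)=27t+22$ vertices, proving (e). ∎

## 5. Clique cover

**Proof of Theorem 3.** Membership in NP is clear. For hardness, take a 3-CNF formula with $n$ variables. We may assume that no clause contains both a variable and its negation.

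*Construction.* Fix an odd $t\ge1$ and put $s=2t+3$. Define three subsets of $\mathbb Z_{3s}$:
$$N_0=\{0,\ s,\ 2s+t+1\},\qquad N_1=\{s,\ 2s,\ t+1\},\qquad N_2=\{2s,\ 0,\ s+t+1\}.$$
Translation by $s$ permutes these sets cyclically. Also, $N_0\cap N_1=\{s\}$ and $N_1\cap N_2=\{2s\}$.

Start with a clique $K$ containing one vertex for each clause and one vertex $a_z$ for each variable $z$. For each $z$, define three disjoint subsets of $K$:

- $X_0^z$ is the set of clauses containing the literal $z$;
- $X_1^z=\{a_z\}$;
- $X_2^z$ is the set of clauses containing the literal $\neg z$.

For each $z$, add a cycle $D_z$ of length $3s$, with vertices labeled in order by $\mathbb Z_{3s}$. Join every vertex of $X_i^z$ to the vertices of $D_z$ with labels in $N_i$. There are no other edges. Call the resulting graph $G$, and put $k=n(3s+1)/2$.

*All holes are odd.* A hole disjoint from $K$ is some $D_z$, and has odd length $3s=6t+9$. Any other hole consists of one vertex or two adjacent vertices of $K$, together with a subpath of a single cycle $D_z$.

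Suppose it has one vertex in $K$. Then the subpath joins two cyclically consecutive members of some $N_i$. Its length is $s$, $s+t+1$ or $t+2$. The hole has length $2t+5$, $3t+6$ or $t+4$, and each is odd.

Suppose it has two vertices in $K$. Each is adjacent to one end of the subpath and to none of its other vertices. They therefore belong to different sets $X_i^z$. By the rotational symmetry of the sets $N_i$, it suffices to consider $X_0^z$ and $X_1^z$. In cyclic order, the members of $N_0\cup N_1$ are as follows.

| Label | $0$ | $t+1$ | $s$ | $2s$ | $2s+t+1$ |
|---|---|---|---|---|---|
| Belongs to | $N_0$ only | $N_1$ only | both | $N_1$ only | $N_0$ only |

The subpath joins two cyclically consecutive entries, one in $N_0$ only and the other in $N_1$ only. Its length is therefore $t+1$, and the hole has odd length $t+4$.

Thus all holes are odd and have length between $t+4$ and $6t+9$.

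*A satisfying assignment gives a cover.* If $z$ is true, take the clique formed by $X_0^z\cup X_1^z$ and vertex $s$ of $D_z$. If $z$ is false, take the clique formed by $X_1^z\cup X_2^z$ and vertex $2s$ of $D_z$. Cover the rest of $D_z$ by $(3s-1)/2$ edges. This uses $k$ cliques in total. They cover every cycle and every $a_z$. They also cover every clause vertex, because the assignment is satisfying.

*A cover gives a satisfying assignment.* A cover by at most $k$ cliques yields a partition into at most $k$ cliques. Each clique meets at most one cycle $D_z$, and meets it in at most two vertices. So at least $(3s+1)/2$ parts meet each cycle.

By the choice of $k$, exactly this many parts meet each cycle, and every part meets a cycle. Hence exactly one part meets $D_z$ in a single vertex, which we call $d_z$. All other parts meeting $D_z$ contain an edge of it.

No vertex of $K$ is adjacent to both ends of an edge of any $D_z$. Every vertex of $K$ therefore lies in a part with some $d_z$, and is adjacent to it. In particular, $a_z$ is adjacent to $d_z$, since it has no neighbors on other cycles. So $d_z\in N_1$.

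Declare $z$ true if and only if $d_z=s$. Every clause vertex is adjacent to some $d_z$, and so lies in $X_0^z$ or $X_2^z$ for that $z$. In the first case, $d_z\in N_0\cap N_1=\{s\}$, so $z$ is true. In the second case, $d_z\in N_1\cap N_2=\{2s\}$, so $z$ is false. In both cases the clause is satisfied. ∎

## 6. Open questions

Our reduction gives an additive gap of one. It does not bear on the conjectured bound $\chi\le\lceil5\omega/4\rceil$ for even-hole-free graphs (see [11]). It suggests two further questions.

1. Is $\chi-\chi_f$ bounded by an absolute constant on even-hole-free graphs?
2. For fixed odd $\ell$, can graphs whose holes all have length $\ell$ be colored in polynomial time? The answer is yes for rings [14], while Theorem 2 shows that a fixed finite set of odd lengths already allows hardness.
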